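\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{hyperref}
\DeclareMathOperator*{\E}{\mathbb{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fF}{\mathfrak{F}}

\title{Multicolour Ramsey numbers of binary planes and solids\\ via a relative inverse theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $n_k(r)$ be the least $n$ such that every $r$-colouring of $\F_2^n\setminus\{0\}$ is constant on the non-zero points of some $k$-dimensional subspace. Schur's argument gives $n_2(r)=O(r\log r)$, but no subexponential bound in $r$ seems to have been known for any $k\geq3$. We show that $n_3(r)\leq r^{O(1)}$ and $n_4(r)\leq\exp(O((\log r)^{O(1)}))$. In particular, the multicolour Ramsey number of the Fano plane grows polynomially. The same bounds hold for all binary configurations of complexity two and three, respectively. The proof rests on an inverse theorem relative to level sets of non-classical cubic polynomials, in which the density increment does not depend on the number of polynomials.
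\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the number of colours in the Ramsey theorem for vector spaces. Given integers $k,r\geq2$, how large must $n$ be in order that every $r$-colouring of $\F_2^n\setminus\{0\}$ admit a $k$-dimensional subspace whose non-zero points all have the same colour? We write $n_k(r)$ for the least such $n$, which exists by a theorem of Graham and Rothschild \cite{graham-rothschild}. In projective language, the cases $k=2,3,4$ ask for a monochromatic line, Fano plane and solid. If we split $(k-1)r$ coordinates into $r$ equal blocks and colour each vector by its first non-zero block, we see that $n_k(r)>(k-1)r$. The problem we consider is whether, for fixed $k$, the growth of $n_k(r)$ is polynomial.

Let us recall what is known. For $k=2$, Schur's reduction to the Ramsey number of the triangle gives $n_2(r)=O(r\log r)$. For general $k$, Taylor's work on the disjoint unions theorem \cite{taylor} gives a bound of tower type. These numbers and their off-diagonal variants have more recently been studied by Nelson and Nomoto \cite{nelson-nomoto}, Frederickson and Yepremyan \cite{frederickson-yepremyan}, and Hunter and Pohoata \cite{hunter-pohoata}.

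Our problem is also the binary case of a central quantitative question about Rado's theorem: is a partition regular system always solvable monochromatically in an ambient set of size $\exp(r^{O(1)})$? For a single equation in the integers, this was shown by Cwalina and Schoen \cite{cwalina-schoen}; see also \cite{sanders-single}. For systems, Chapman and Prendiville \cite{chapman-prendiville} obtained a doubly exponential bound for Brauer configurations, and Sanders \cite{sanders-bootstrapping} did so in general. Sanders \cite{sanders-modular} has since suggested that a single exponential may suffice in the modular setting. In a vector space, arguments of the doubly exponential kind give up at least a constant proportion of the dimension at each of polynomially many steps, so they cannot bound $n_3(r)$ by less than an exponential.

The work closest to ours is that of Prendiville \cite{prendiville}. He proved an inverse theorem for the $U^3$-norm relative to quadratic level sets in odd characteristic, and deduced that polynomial dimension suffices for the configuration $\{x,x+d,x+2d,d\}$, which has complexity two. We know of no comparable result for the Fano plane, or for a non-invariant configuration of complexity three. We prove the following.

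\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $r\geq2$,
\[n_3(r)\leq r^{C}\qquad\text{and}\qquad n_4(r)\leq\exp(C(\log r)^C).\]
\end{theorem}

The first bound settles the problem for $k=3$. For $k=4$ we fall short of a polynomial bound, and for $k\geq5$ we prove nothing. The loss at $k=4$ comes only from the bound in the inverse theorem for the $U^4$-norm that we quote. Remark \ref{rem:limits} says more about both points.

The main external inputs are the inverse theorems of Gowers, Green, Manners and Tao \cite{ggmt} and of Mili\'cevi\'c \cite{milicevic-u4}. From \cite{cwalina-schoen,chapman-prendiville,sanders-bootstrapping} we take the idea of tracking the densities of all colours on translates of one structured set. From \cite{prendiville} we take the idea of running the iteration on polynomial level sets instead of subspaces. Two further things are needed.

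First, a level set of $R$ polynomials has density exponentially small in $R$, and a direct use of the inverse theorem gives an increment which is at least as small. We therefore look for the increment on a random affine subspace inside the level set, where nothing is lost. The inverse theorem on the whole space is used only to show that the polynomials found there are restrictions of global ones.

Second, the polynomials must remain equidistributed without their number growing quickly. We regularise after cutting the ambient space down to the span of a large subspace and of the configuration being tracked. The number of new polynomials is then independent of how much equidistribution we ask for.

Section \ref{sec:inverse} contains the relative inverse theorem. In Section \ref{sec:ramsey} we prove Theorem \ref{thm:general}, which treats general configurations and implies Theorem \ref{thm:main}. The facts about polynomials and uniformity norms that we use are stated in Appendix \ref{app:background}.

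\bigskip

\noindent\textbf{Notational conventions.} All vector spaces are finite and over $\F_2$, and logarithms are to base $2$. We put $[m]=\{1,\ldots,m\}$ and $\cL(\delta)=\log(2/\delta)$, and $\E_{x\in X}$ or $\E_X$ denotes an average over $X$. A function is \emph{$1$-bounded} if its modulus is at most $1$ everywhere. We write $\T=\mathbb{R}/\mathbb{Z}$ and $e(t)=\exp(2\pi it)$.

For $P\colon G\to\T$ and $F\colon G\to\mathbb{C}$, let $D_hP(x)=P(x+h)-P(x)$ and $\Delta_hF(x)=F(x+h)\overline{F(x)}$. Given vectors $h_1,\ldots,h_m$ and $I\subseteq[m]$, we write $h_I=\sum_{i\in I}h_i$, and $D_h^I$ for the composition of the operators $D_{h_i}$ with $i\in I$. A \emph{polynomial of degree at most $d$} is a function $G\to\T$ all of whose derivatives of order $d+1$ vanish. Thus our polynomials are the non-classical ones of Tao and Ziegler \cite{tao-ziegler}. The uniformity norms are given by
\[\lVert F\rVert_{U^t}^{2^t}=\E_{x,h_1,\ldots,h_t}\Delta_{h_1}\cdots\Delta_{h_t}F(x).\]
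Finally, $c_j(\delta)$ denotes the correlation guaranteed by the inverse theorem for the $U^{j+1}$-norm, as specified in Theorem \ref{thm:inverse}.

\section{A relative inverse theorem}\label{sec:inverse}

We start with the structures on which the iteration will take place.

\begin{definition}\label{def:factor}
A \emph{factor} on a vector space $G$ is a finite additive group $\cP$ of polynomials on $G$ which have degree at most $3$ and vanish at $0$. We write $\cP_{\leq d}$ for its subgroup of elements of degree at most $d$. The factor is \emph{$\varepsilon$-regular} if $\lVert e(P)\rVert_{U^{\deg P}}\leq\varepsilon$ for every non-zero $P\in\cP$. We define $\pi\colon G\to\mathrm{Hom}(\cP,\T)$ by $\pi(x)(P)=P(x)$. The non-empty fibres of $\pi$ are the \emph{atoms} of $\cP$.
\end{definition}

The regularity condition always holds for $P$ of degree $1$, since $e(P)$ then has mean zero.

\begin{definition}\label{def:frame}
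A \emph{frame} indexed by a vector space $V$ is a triple $\fF=(G,\cP,a)$, where $\cP$ is a factor on $G$ and $a\colon V\to\mathrm{Hom}(\cP,\T)$ is a map for which the set
\[\Omega(\fF)=\{\phi\colon V\to G\text{ linear}\mid\pi\circ\phi=a\}\]
is non-empty. Its \emph{cells} are the atoms $Z_v=\pi^{-1}(a(v))$ for $v\in V$. It is \emph{$\varepsilon$-regular} if $\cP$ is.
\end{definition}

Note that $Z_0=\pi^{-1}(0)$. If $\psi\colon V'\to V$ is linear, then $(G,\cP,a\circ\psi)$ is a frame indexed by $V'$. Taking $\psi$ to be an inclusion gives the restriction $\fF|_{V'}$. Taking it to be the projection $V\times\F_2^K\to V$ gives a frame which we denote by $\fF^{[K]}$. For $\phi\in\Omega(\fF^{[K]})$ and $v\in V$, the formula $\phi_v(w)=\phi(v,w)$ defines an affine map from $\F_2^K$ into $Z_v$. This section is devoted to the following result.

\begin{theorem}\label{thm:relative}
There is an absolute constant $C\geq1$ with the following property. Let $s\in\{2,3\}$, $\delta\in(0,1]$ and $R\geq1$, and put $K=\lceil(2R\cL(\delta))^C\rceil$. Let $\fF=(G,\cP,a)$ be an $\varepsilon$-regular frame indexed by $V$, where
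\[|\cP|\leq2^R,\qquad\varepsilon\leq2^{-R(\dim V+K)^3-K-3}.\]
Let $v\in V\setminus\{0\}$ and let $f\colon Z_v\to[-1,1]$ have mean zero. Suppose that $\lVert f\circ\phi_v\rVert_{U^{s+1}}\geq\delta$ for a proportion at least $\delta$ of the maps $\phi\in\Omega(\fF^{[K]})$. Then there exist a subspace $H\leq G$ of codimension at most $K$, a polynomial $P$ on $G$ of degree at most $s$ and a function $g\colon G\to[0,1]$ such that $g(x)$ depends only on $x+H$ and $P(x)$, and
\[\E_{Z_v}g\geq2^{-K},\qquad\E_{Z_v}fg\geq\frac{c_s(\delta)}{16}\E_{Z_v}g.\]
\end{theorem}

The point is that the increment $c_s(\delta)/16$ does not involve $R$. We prepare for the proof with two lemmas. The first is an equidistribution statement of a familiar type; compare \cite{green-tao-polynomials,bfhhl}.

\begin{lemma}\label{lm:equidistribution}
Let $\fF=(G,\cP,a)$ be an $\varepsilon$-regular frame indexed by a space $V$ of dimension $m$. Suppose that $|\cP|\leq2^R$ and $2^{Rm^3+3}\varepsilon\leq\theta\leq1$, and let $\phi$ be uniform on $\Omega(\fF)$.
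\begin{itemize}
\item[(i)] We have $|\Omega(\fF)|\geq2^{-Rm^3-1}|G|^m$.
\item[(ii)] If $V'\leq V$ and $g$ is a $1$-bounded function on $\Omega(\fF|_{V'})$, then $\E g(\phi|_{V'})$ is within $\theta$ of the mean of $g$.
\item[(iii)] If $u,v\in V$ are distinct and non-zero and $F,F'$ are $1$-bounded, then
\[\Bigl|\E F(\phi(u))F'(\phi(v))-\E_{Z_u}F\cdot\E_{Z_v}F'\Bigr|\leq\theta.\]
\end{itemize}
\end{lemma}

\begin{proof}
Take a basis of $V$ whose first $m'$ elements span $V'$, and identify a linear map $V\to G$ with the tuple $h\in G^m$ of images of the basis. For non-empty $I\subseteq[m]$, let $y_I(h)$ be the homomorphism $P\mapsto D_h^IP(0)$. It belongs to the annihilator $Y_I$ of $\cP_{\leq|I|-1}$, which is trivial if $|I|>3$. By \eqref{eq:newton} and M\"obius inversion, $\Omega(\fF)$ is obtained by prescribing all the values $y_I(h)$, and $\Omega(\fF|_{V'})$ by prescribing those with $I\subseteq[m']$.

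Let $\mathcal{E}$ be the event that $y_I(h)$ has its prescribed value for all $I\not\subseteq[m']$, and let $N=\prod_{I\not\subseteq[m']}|Y_I|\leq2^{Rm^3}$. We claim that every $1$-bounded function $g$ of $h_1,\ldots,h_{m'}$ satisfies
\begin{equation}\label{eq:extension}
\Bigl|\E_{h\in G^m}g1_{\mathcal{E}}-N^{-1}\E_{h\in G^m}g\Bigr|\leq\varepsilon.
\end{equation}
By Fourier expansion on $\prod_{I\not\subseteq[m']}Y_I$, it suffices to show that $|\E g\,e(\Theta)|\leq\varepsilon$ whenever
\[\Theta(h)=\sum_{I\not\subseteq[m']}D_h^IP_I(0),\]
where each $P_I\in\cP$ is zero or has degree at least $|I|$, and not all $P_I$ are zero.

Let $d$ be the largest of the degrees, let $I$ be maximal under inclusion subject to $\deg P_I=d$, and pick $i_0\in I\setminus[m']$. Apply the Cauchy--Schwarz inequality $d-|I|+1$ times in the variable $h_{i_0}$, and then once in each of the other variables $h_i$ with $i\in I$. The first application removes $g$. The resulting $d$ derivatives annihilate the term indexed by $I'$ if $I'\not\supseteq I$, since it omits one of the variables, and also if $I'\supsetneq I$, since it has degree less than $d$. In the remaining term $\sum_{S\subseteq I}(-1)^{|I\setminus S|}P_I(h_S)$, only $S=I$ survives. Hence $|\E g\,e(\Theta)|\leq\lVert e(P_I)\rVert_{U^d}\leq\varepsilon$, proving \eqref{eq:extension}.

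Let $p$ be the density of $\Omega(\fF)$ in $G^m$. The case $m'=0$, $g=1$ of \eqref{eq:extension} gives $p\geq2^{-Rm^3}-\varepsilon$ and hence (i). For (ii), let $\bar g$ be the mean of $g$. Applying \eqref{eq:extension} both to $g$, extended by zero, and to the indicator of $\Omega(\fF|_{V'})$, we get $|\E_hg1_{\Omega(\fF)}-p\bar g|\leq2\varepsilon$. Thus the error in (ii) is at most $2\varepsilon/p\leq\theta/2$.

For (iii), we may therefore pass to the span of $u$ and $v$ at the cost of an error $\theta/2$. Consider
\[\Lambda(F,F')=\E_{x,y\in G}(F1_{Z_u})(x)\,(F'1_{Z_v})(y)\,1_{Z_{u+v}}(x+y)\]
and substitute $1_{Z_{u+v}}=\E_{P\in\cP}e(P-a(u+v)(P))$. Each $P$ of degree at least $2$ gives a term of modulus at most $\lVert e(P)\rVert_{U^2}\leq\varepsilon$, by \eqref{eq:box}. If $\deg P\leq1$, then $P$ is additive, so the phase equals $1$ for all $x\in Z_u$ and $y\in Z_v$; here we use that $\Omega(\fF)$ is non-empty. It follows that $\Lambda(F,F')$ is within $2\varepsilon$ of $\Lambda(1,1)\E_{Z_u}F\,\E_{Z_v}F'$. Dividing by $\Lambda(1,1)\geq2^{-8R-1}$ completes the proof.
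\end{proof}

The one-dimensional cases of (i) and (ii) say that every atom has density at least $2^{-R-1}$, and that $\phi(v)$ is nearly uniform on $Z_v$ for $v\neq0$. Our second lemma compares the cubes that occur in a frame with arbitrary cubes.

\begin{lemma}\label{lm:cubes}
Let $\cP$ be an $\varepsilon$-regular factor on $G$, let $Z_0=\pi^{-1}(0)$ and let $t\geq2$. If $F\colon G\to\mathbb{C}$ is $1$-bounded and supported on a single atom, then
\[\Bigl|\E_{x,h_1,\ldots,h_t\in G}\Delta_{h_1}\cdots\Delta_{h_t}F(x)\prod_{S\subseteq[t]}1_{Z_0}(h_S)\Bigr|\leq\max(\lVert F\rVert_{U^t},\varepsilon).\]
\end{lemma}

\begin{proof}
Write $1_{Z_0}(h_{[t]})=\E_{P\in\cP}e(P(h_{[t]}))$ and fix $P$ and $x$. Apart from $F(x+h_{[t]})e(P(h_{[t]}))$, every factor is independent of some $h_i$. By \eqref{eq:box}, the average over $h$ is at most $\lVert F(x+\cdot)e(P)\rVert_{U^t}$ in modulus. Now
\[\E_x\lVert F(x+\cdot)e(P)\rVert_{U^t}^{2^t}=\E_{h}\Bigl(\E_x\Delta_{h_1}\cdots\Delta_{h_t}F(x)\Bigr)\Bigl(\E_ye(D_h^{[t]}P(y))\Bigr).\]
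If $\deg P>t$, the Cauchy--Schwarz inequality bounds this by $\lVert e(P)\rVert_{U^{t+1}}^{2^t}\leq\varepsilon^{2^t}$. If $\deg P\leq t$, then $D_h^{[t]}P$ is constant. This constant is zero whenever the first bracket is non-zero, because a cube with sides $h_1,\ldots,h_t$ then lies in an atom. So in this case the expression equals $\lVert F\rVert_{U^t}^{2^t}$. The lemma follows by H\"older's inequality.
\end{proof}

We can now prove Theorem \ref{thm:relative}. Step 1 applies the inverse theorem to a dual function, a device used for instance by Peluse and Prendiville \cite{peluse-prendiville}. Comparing the polynomial structure of a function with that of its restriction to a random subspace is a theme from property testing; see Hatami and Lovett \cite{hatami-lovett}.

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Put $Z=Z_v$, $W=\F_2^K$ and $\gamma=c_s(\delta)/4$. Let $\phi$ be uniform on $\Omega(\fF^{[K]})$ and write $\rho=\phi_v$, so that $\rho\colon W\to Z$ is a random affine map. Lemma \ref{lm:equidistribution} applies to $\fF^{[K]}$ with $\theta=2^{-K}$.

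Call a codimension \emph{small} if it is at most $(2R\cL(\delta))^{O(1)}$, and a positive number \emph{moderate} if it is at least $2^{-(2R\cL(\delta))^{O(1)}}$. The implied constants are absolute and do not depend on $C$. The number $\gamma$ is moderate, and so is $c_3(\beta)$ for any moderate $\beta$. Only a bounded number of these implied constants will occur. We choose $C$ last, so that $2^{-K}$ and $\varepsilon$ are negligible compared with all the moderate quantities below.

The vectors $(v,w)$ with $w\in W$ are distinct and non-zero. Applying Lemma \ref{lm:equidistribution}(iii) to $(F-\E_ZF)/2$, we find that every $F\colon Z\to[-1,1]$ satisfies
\begin{equation}\label{eq:sampling}
\E_\phi\Bigl|\E_{W}F\circ\rho-\E_ZF\Bigr|^2\leq8\cdot2^{-K}.
\end{equation}

\medskip
\noindent\emph{Step 1: lifting a local phase.} Let $j\in\{1,2,3\}$. Suppose that to each $\phi$ we have assigned a function $\psi_\phi=\sum_Q\lambda_Qe(Q)$ on $W$, where the $Q$ are polynomials of degree at most $j$ and $\sum_Q|\lambda_Q|\leq1$. Suppose also that some $1$-bounded $F\colon Z\to\mathbb{C}$ satisfies
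\[\Bigl|\E_{\phi,w}F(\rho(w))\overline{\psi_\phi(w)}\Bigr|\geq\beta,\]
where $\beta$ is moderate. We claim that there is a polynomial $P'$ on $G$ of degree at most $j$ such that
\begin{equation}\label{eq:lift}
\mathbb{P}_\phi\Bigl(\bigl|\E_w\psi_\phi(w)e(-P'(\rho(w)))\bigr|\geq\beta'\Bigr)\geq\beta',
\end{equation}
where $\beta'$ is moderate and depends only on $\beta$ and $R$.

Let $\Psi(x)$ be the conditional expectation of $\psi_\phi(w)$ given $\rho(w)=x$, with $\Psi(x)=0$ if this event has probability zero. Then $\Psi$ is $1$-bounded and supported on $Z$. By the Cauchy--Schwarz inequality and \eqref{eq:direct},
\[\beta^2\leq\E_{\phi,w}|\Psi(\rho(w))|^2=\E_{\phi,w}\Psi(\rho(w))\overline{\psi_\phi(w)}\leq\E_\phi\lVert\Psi\circ\rho\rVert_{U^{t}},\]
where $t=j+1\leq4$. Hence $\E_\phi\lVert\Psi\circ\rho\rVert_{U^t}^{2^t}\geq\beta^{32}$.

Expand the last norm as an average over a base point $w_0$ and sides $w_1,\ldots,w_t$. Except with probability at most $2^{t-K}$, the vectors $(v,w_0),(0,w_1),\ldots,(0,w_t)$ are linearly independent. In that case, Lemma \ref{lm:equidistribution}(ii) shows that the expectation over $\phi$ is within $2^{-K}$ of the average of $\Delta_{h_1}\cdots\Delta_{h_t}\Psi(x)$ over the set
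\[\{(x,h)\in G\times G^t\mid x+h_S\in Z\text{ and }h_S\in Z_0\text{ for all }S\subseteq[t]\}.\]
By Lemma \ref{lm:equidistribution}(i), this set has density at least $2^{-125R-1}$. As $\varepsilon$ is negligible, Lemma \ref{lm:cubes} gives $\lVert\Psi\rVert_{U^t}\geq\beta_1$, where $\beta_1=2^{-125R-2}\beta^{32}$.

Theorem \ref{thm:inverse} now provides $P'$ of degree at most $j$ with
\[\bigl|\E_Z\Psi e(-P')\bigr|\geq\bigl|\E_G\Psi e(-P')\bigr|\geq c_3(\beta_1).\]
By Lemma \ref{lm:equidistribution}(ii) and the definition of $\Psi$, it follows that $|\E_{\phi,w}\psi_\phi(w)e(-P'(\rho(w)))|\geq c_3(\beta_1)/2$. This implies \eqref{eq:lift} with $\beta'=c_3(\beta_1)/4$.

\medskip
\noindent\emph{Step 2: lowering the degree.} For $0\leq j\leq s$, let $(\mathrm{H}_j)$ be the following statement. There is a polynomial $P$ on $G$ of degree at most $s$ such that, with moderate probability, one can find an affine subspace $W'\subseteq W$ of small codimension and a polynomial $Q$ on $W$ of degree at most $j$ satisfying
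\begin{equation}\label{eq:one_sided}
\mathrm{Re}\E_{w\in W'}f(\rho(w))\bigl(1+e(P(\rho(w))+Q(w))\bigr)\geq2\gamma.
\end{equation}
Here $W'$ and $Q$ may depend on $\phi$, but $P$ may not. We prove $(\mathrm{H}_j)$ by downward induction.

By hypothesis and \eqref{eq:sampling}, with probability at least $\delta/2$ we have both $\lVert f\circ\rho\rVert_{U^{s+1}}\geq\delta$ and $\E_Wf\circ\rho\geq-2\gamma$. Theorem \ref{thm:inverse} then gives $Q$ of degree at most $s$ with $\E_W(f\circ\rho)e(Q)\geq4\gamma$, after adjusting its constant term. So $(\mathrm{H}_s)$ holds with $P=0$ and $W'=W$.

Assume $(\mathrm{H}_j)$ for some $j\geq1$. If $\E_{W'}f\circ\rho\geq\gamma$ for at least half of the maps $\phi$ in question, then $(\mathrm{H}_{j-1})$ holds with $P=0$ and $Q=0$. Otherwise, for at least half of them we have, in addition to \eqref{eq:one_sided},
\[\mathrm{Re}\E_{W'}(f\circ\rho)\,e(P\circ\rho+Q)\geq\gamma.\]
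Put $\psi_\phi=1_{W'}e(-Q)$ for these $\phi$ and $\psi_\phi=0$ for all others. Since $1_{W'}$ is an average of signed characters, Step 1 applies with $F=fe(P)$. We obtain $P'$ of degree at most $j$ such that, with moderate probability, \eqref{eq:one_sided} holds and $|\E_{W'}e(Q+P'\circ\rho)|$ is moderate.

For such $\phi$, the $U^j$-norm of $e(Q+P'\circ\rho)$ on $W'$ is moderate as well. By Theorem \ref{thm:rank}, we can partition $W'$ into affine subspaces of small codimension, on each of which $Q+P'\circ\rho$ has degree at most $j-1$. Inequality \eqref{eq:one_sided} persists on one of them, say $W''$. Using an affine projection onto $W''$, choose a polynomial $Q'$ on $W$ of degree at most $j-1$ which agrees with $Q+P'\circ\rho$ on $W''$. Then $P\circ\rho+Q=(P-P')\circ\rho+Q'$ on $W''$, so $(\mathrm{H}_{j-1})$ holds with $P-P'$ in place of $P$.

In $(\mathrm{H}_0)$ the polynomial $Q$ is a constant. Round it to a multiple of $1/\lceil10/\gamma\rceil$ and let $c$ be the most popular value. Put
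\[g_0=\tfrac12\bigl(1+\cos2\pi(P+c)\bigr),\qquad F=fg_0.\]
We conclude that there are a moderate $\eta$ and a small $d$ such that, with probability at least $\eta$, some affine subspace $W'$ of codimension at most $d$ satisfies $\E_{W'}F\circ\rho\geq\gamma/2$.

\medskip
\noindent\emph{Step 3: lifting the subspace.} Let $\tau=\gamma2^{-d}/8$. Call a character $\xi$ of $W$ \emph{large} for $\phi$ if $|\E_W(F\circ\rho)\xi|\geq\tau$. By Parseval's identity, there are at most $\tau^{-2}$ of these. Say that a character $\chi$ of $G$ \emph{induces} $\xi$ if $\chi\circ\rho=\pm\xi$.

We construct a set $\Gamma$ of characters of $G$ such that, with probability at least $1-\eta/2$, every large character is induced by a member of $\Gamma$. Start with the empty set. If the current $\Gamma$ fails, then for each offending $\phi$ choose a large $\xi$ which is not yet induced, and put $\psi_\phi=\pm\xi$, with the sign making $\E_W(F\circ\rho)\psi_\phi$ positive. Put $\psi_\phi=0$ for all other $\phi$. Apply Step 1 with $j=1$ and $\beta=\eta\tau/2$. By orthogonality, the character $e(P'-P'(0))$ induces the chosen $\xi$ with probability at least $\beta'$. Adding it to $\Gamma$ raises the expected number of induced large characters by at least $\beta'$. The process therefore stops with $|\Gamma|\leq1/(\beta'\tau^2)$.

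With probability at least $\eta/2$, the subspace $W'$ from Step 2 exists and all large characters are induced by members of $\Gamma$. Let $\Xi$ be the group of characters which are constant on $W'$, and let $\Xi'$ be the subgroup generated by its large elements. Let $W''$ be the coset of the annihilator of $\Xi'$ which contains $W'$. By Fourier inversion, the means of $F\circ\rho$ on $W'$ and $W''$ differ by at most $|\Xi\setminus\Xi'|\tau\leq\gamma/8$. Moreover, $W''=\rho^{-1}(X)$ for an affine subspace $X\subseteq G$ obtained by prescribing the values of at most $d$ members of $\Gamma$.

There are at most $(2|\Gamma|+1)^d$ such $X$. Hence a single $X$ satisfies
\[\E_W1_X\circ\rho\geq2^{-d},\qquad\E_W(F1_X)\circ\rho\geq\frac{3\gamma}{8}\E_W1_X\circ\rho\]
with moderate probability. By \eqref{eq:sampling}, there is such a $\phi$ for which the two averages are within $\gamma2^{-d}/16$ of $\E_Z1_X$ and $\E_ZF1_X$ respectively. Therefore
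\[\E_ZF1_X\geq\frac{\gamma}{4}\max\bigl(\E_Z1_X,\,2^{-d}\bigr).\]
Take $g=g_01_X$ and let $H$ be the subspace parallel to $X$. Since $fg=F1_X$ and $fg\leq g\leq1_X$, we have $\E_Zfg\geq(\gamma/4)\E_Zg$ and $\E_Zg\geq\gamma2^{-d}/4\geq2^{-K}$.
\end{proof}

\section{Ramsey numbers of configurations of complexity at most three}\label{sec:ramsey}

Let $M$ be a non-empty subset of $\F_2^k\setminus\{0\}$. A \emph{copy} of $M$ in $\F_2^n$ is its image under an injective linear map $\F_2^k\to\F_2^n$. Following Green and Tao \cite{green-tao-linear}, we say that $M$ has \emph{complexity at most $s$} if, for each $v\in M$, the set $M\setminus\{v\}$ can be covered by $s+1$ subspaces not containing $v$. We shall prove the following.

\begin{theorem}\label{thm:general}
Let $s\in\{2,3\}$, let $M\subseteq\F_2^k\setminus\{0\}$ have complexity at most $s$ and let $r\geq2$. Put $\delta=(4r)^{-|M|}/(4|M|)$. If $\F_2^n\setminus\{0\}$ has an $r$-colouring with no monochromatic copy of $M$, then
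\[n\leq\bigl(r/c_s(\delta)\bigr)^{O_k(1)}.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:general}]
Given a non-zero $v\in\F_2^k$, choose coordinates in which $v=(1,\ldots,1)$. The $k$ coordinate hyperplanes cover all other vectors, so $\F_2^k\setminus\{0\}$ has complexity at most $k-1$. Apply Theorem \ref{thm:general} with $k\in\{3,4\}$ and $s=k-1$, and insert the values of $c_2$ and $c_3$ from Theorem \ref{thm:inverse}.
\end{proof}

\noindent\textbf{Outline of the argument.} We work with one frame which reserves a $k$-dimensional space of indices for each colour. The aim is to find a colour that is dense and uniform on all the non-zero cells reserved for it. Progress is measured by a weighted sum of the densities on these cells, with weights that decrease rapidly along a flag of subspaces.

Some colour is dense on $Z_0$. If it is sparse on one of its own cells, a linear change of indices increases the weighted sum at no cost. Otherwise, the absence of monochromatic copies means that it is non-uniform on some cell. Theorem \ref{thm:relative} then increases its density there. The other densities are almost unchanged on average, since distinct cells are nearly independent.

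\bigskip

For the rest of this section, fix $s$, $M$, $r$ and $\delta$ as in Theorem \ref{thm:general}, together with a colouring $A_1,\ldots,A_r$ of $\F_2^n\setminus\{0\}$ which has no monochromatic copy of $M$. Let $V=V_1\oplus\cdots\oplus V_r$, where $V_i$ has basis $e_{i,1},\ldots,e_{i,k}$, and put $J=\dim V=kr$. For $m\in[k]$, let $V_{i,m}$ be the span of $e_{i,m},\ldots,e_{i,k}$, and let $S_{i,m}=V_{i,m}\setminus V_{i,m+1}$, where $V_{i,k+1}=\{0\}$. Define
\[\lambda=\frac{1}{2^{k+4}r},\qquad\kappa=\frac{\lambda^{k+1}c_s(\delta)}{32},\qquad b=3(J+1)^3,\qquad R=8b^2\lceil1+1/\kappa\rceil.\]
Let $K\geq R$ be given by Theorem \ref{thm:relative} for these $\delta$ and $R$, and set
\[\varepsilon=2^{-R(J+K)^3-2K-3}.\]
Thus Lemma \ref{lm:equidistribution} holds with $\theta=2^{-2K}$ for every $\varepsilon$-regular frame with $|\cP|\leq2^R$ whose index space has dimension at most $J+K$.

Consider a frame $\fF=(G,\cP,a)$ indexed by $V$, with $G\leq\F_2^n$. Write $\alpha_i(u)$ for the density of $A_i$ in $Z_u$, and $\bar\alpha_{i,m}$ for its average over $u\in S_{i,m}$. The \emph{potential} of $\fF$ and the \emph{size} of $\cP$ are
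\[\Phi(\fF)=\sum_{i=1}^r\sum_{m=1}^k\lambda^m\bar\alpha_{i,m},\qquad\sigma(\cP)=\log|\cP|+b\log|\cP/\cP_{\leq1}|+3b^2\log|\cP/\cP_{\leq2}|.\]
The weights in $\Phi$ sum to at most $1$. The size is a non-negative integer, because a factor is a $2$-group. It does not increase when $\cP$ is restricted to a subspace, and it satisfies $\sigma(\cP+\cP')\leq\sigma(\cP)+\sigma(\cP')$. The iterative step is as follows.

\begin{proposition}\label{prop:increment}
Let $\fF=(G,\cP,a)$ be an $\varepsilon$-regular frame indexed by $V$, with $G\leq\F_2^n$, $\dim G\geq4K$ and $\sigma(\cP)\leq R-8b^2$. Then there is an $\varepsilon$-regular frame $\fF'=(G',\cP',a')$ indexed by $V$, with $G'\leq G$, such that
\[\Phi(\fF')\geq\Phi(\fF)+\kappa,\qquad\sigma(\cP')\leq\sigma(\cP)+8b^2,\qquad\dim G'\geq\dim G-K^{O(1)}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general} assuming Proposition \ref{prop:increment}]
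Begin with $G=\F_2^n$ and $\cP=\{0\}$, and apply the proposition for as long as possible. Since $0\leq\Phi\leq1$, there are at most $1/\kappa$ steps. The size never exceeds $8b^2/\kappa\leq R-8b^2$, so the process can stop only because the dimension has fallen below $4K$. Hence $n\leq4K+K^{O(1)}/\kappa$. Both $1/\kappa$ and $K$ are at most $(r/c_s(\delta))^{O_k(1)}$.
\end{proof}

To prove the proposition, we need a regularisation lemma. As in the argument of Green and Tao \cite{green-tao-polynomials}, an irregular polynomial is exchanged for polynomials of lower degree. The difference is that here $\varepsilon$ affects only the dimension of the ambient space, and not the size of the factor.

\begin{lemma}\label{lm:regularisation}
Let $\fF=(G,\cP,a)$ be any frame indexed by $V$. Then $\Omega(\fF)$ can be partitioned into sets $\Omega(\fF')$, where each $\fF'=(G',\cP',a')$ is an $\varepsilon$-regular frame with $G'\leq G$ and
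\[\sigma(\cP')\leq\sigma(\cP),\qquad\dim G'\geq\dim G-\sigma(\cP)\cL(\varepsilon)^{O(1)}.\]
\end{lemma}

\begin{proof}
We use induction on $\sigma(\cP)$. Suppose that $\cP$ is not $\varepsilon$-regular, so that some $P\in\cP$ of degree $d\in\{2,3\}$ has $\lVert e(P)\rVert_{U^d}>\varepsilon$. Let $H\leq G$ be the subspace of codimension $\cL(\varepsilon)^{O(1)}$ given by Theorem \ref{thm:rank}. It suffices to partition $\Omega(\fF)$ using frames of strictly smaller size whose ambient spaces contain $H$.

First classify the maps $\phi\in\Omega(\fF)$ by the induced map $V\to G/H$. Fix a class. The space $G'=H+\phi(V)$ depends only on the class, and we can write $G'=H\oplus E$ with $\dim E\leq J$. Let $p_H$ and $p_E$ be the two projections. Let $\Lambda$ be the group of homomorphisms $G'\to\T$ vanishing on $H$, so that $|\Lambda|\leq2^J$.

We shall find a factor $\cP'\supseteq\Lambda$ on $G'$ such that $\sigma(\cP')<\sigma(\cP)$ and every member of $\cP$ is constant on the atoms of $\cP'$. Given this, split the class according to $a'=\pi'\circ\phi$, where $\pi'$ is the evaluation map of $\cP'$. Any linear map $V\to G'$ with the same $a'$ as $\phi$ agrees with $\phi$ modulo $H$ and lies in $\Omega(\fF)$. So each part is exactly a set $\Omega(G',\cP',a')$, as required.

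Suppose that $d=2$. Then $P$ is invariant under $H$, so $P=P\circ p_E$ on $G'$. Put
\[\cP'=\{Q|_{G'}-Q\circ p_E\mid Q\in\cP\}+\Lambda.\]
The values of $\Lambda$ determine $p_E$, so each $Q\in\cP$ is constant on the atoms of $\cP'$. The homomorphism $Q\mapsto Q|_{G'}-Q\circ p_E$ does not increase degrees. It therefore induces surjections $\cP/\cP_{\leq j}\to\cP'/\cP'_{\leq j}$ for $j=1,2$. For $j=1$, the class of $P$ is a non-zero element of the kernel. Hence $\sigma(\cP')\leq\sigma(\cP)+J-b<\sigma(\cP)$.

Suppose that $d=3$. The group $\cP/\cP_{\leq2}$ has exponent $2$, so $\cP$ has a subgroup $\cP^\circ$ of index $2$ which contains $\cP_{\leq2}$ but not $P$. Let $(u_i)$ be a basis of $E$. For each set $I$ of at most three indices, define
\[Q_I(x)=D_u^IP(p_H(x))-D_u^IP(0).\]
These polynomials have degree at most $2$; for $I=\varnothing$, this is by the choice of $H$. Each has order at most $4$, so together with $\Lambda$ they generate a group of order at most $2^{J+2(J+1)^3}\leq2^b$. Let $\cP'$ be the sum of this group and the restriction of $\cP^\circ$ to $G'$. By \eqref{eq:newton}, the value $P(x)$ is determined by $p_E(x)$ and the values $Q_I(x)$. Hence all members of $\cP$ are constant on the atoms of $\cP'$. Finally, $\sigma(\cP')\leq\sigma(\cP)-3b^2+b+b^2<\sigma(\cP)$.
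\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:increment}]
Suppose first that there are $i\in[r]$, $m\in[k]$ and $v\in V_{i,m}$ such that
\begin{equation}\label{eq:unbalanced}
\alpha_i(v)\geq\bar\alpha_{i,m}+3\lambda.
\end{equation}
Here $v=0$ is allowed. Choose $z_1,\ldots,z_{m-1}\in V_{i,m}$ uniformly and independently. Let $\psi\colon V\to V$ be the linear map which is the identity on $V_{i'}$ for $i'\neq i$ and satisfies
\[\psi(e_{i,l})=\begin{cases}e_{i,l}+z_l&\text{if }l<m,\\ v&\text{if }l=m,\\ 0&\text{if }l>m.\end{cases}\]
Consider $\fF'=(G,\cP,a\circ\psi)$. If $l<m$ and $u$ is uniform on $S_{i,l}$, then $\psi(u)$ is uniform on $S_{i,l}$, so $\bar\alpha_{i,l}$ is unchanged in expectation. All of $S_{i,m}$ is mapped to $v$, so $\bar\alpha_{i,m}$ increases by at least $3\lambda$. The expected increase in the potential is therefore at least
\[3\lambda^{m+1}-\sum_{l>m}\lambda^l\geq\lambda^{m+1}\geq\kappa,\]
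and some choice of $\psi$ proves the proposition.

Assume from now on that \eqref{eq:unbalanced} never holds. Every cell has at least $2^{4K-R-1}\geq2^{2K}$ elements. In particular, some colour $i$ has $\alpha_i(0)\geq1/(2r)$. The failure of \eqref{eq:unbalanced} for $v=0$ gives $\bar\alpha_{i,m}>1/(2r)-3\lambda$ for all $m$. Its failure on $S_{i,m}$ then shows that each $u\in S_{i,m}$ satisfies
\begin{equation}\label{eq:dense}
\alpha_i(u)\geq\bar\alpha_{i,m}-3\lambda(|S_{i,m}|-1)>\frac1{2r}-3\cdot2^{k-1}\lambda>\frac1{4r}.
\end{equation}

We next locate a cell on which $A_i$ is not uniform. Identify $V_i$ with $\F_2^k$, so that $M\subseteq V_i$. Let $\phi$ be uniform on $\Omega((\fF|_{V_i})^{[K]})$, and let $T\colon V_i\to\F_2^K$ be an independent uniformly random linear map. By Lemma \ref{lm:equidistribution}(ii), for each non-zero $u\in V_i$ we have $\phi(u,Tu)=0$ with probability at most $2^{1-2K}$. If the linear map $u\mapsto\phi(u,Tu)$ is injective, it cannot send $M$ into $A_i$. As $K\geq1/\kappa\geq2^k/\delta$, it follows that
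\[\E_{\phi,T}\prod_{u\in M}1_{A_i}(\phi_u(Tu))\leq2^{k+1-2K}\leq\tfrac12(4r)^{-|M|}.\]
On the other hand, $\prod_{u\in M}\alpha_i(u)\geq(4r)^{-|M|}$ by \eqref{eq:dense}. Let $f_u=1_{A_i}-\alpha_i(u)$, regarded as a function on $Z_u$. Telescoping and applying Lemma \ref{lm:von_neumann} for each $\phi$, we get
\[\sum_{u\in M}\E_\phi\lVert f_u\circ\phi_u\rVert_{U^{s+1}}\geq\tfrac12(4r)^{-|M|}=2|M|\delta.\]
So for some $v\in M$ we have $\lVert f_v\circ\phi_v\rVert_{U^{s+1}}\geq\delta$ with probability at least $\delta$. Theorem \ref{thm:relative} yields $H$, $P$ and $g$ with
\begin{equation}\label{eq:gain}
\E_{Z_v}g\geq2^{-K},\qquad\E_{Z_v}1_{A_i}g\geq\Bigl(\alpha_i(v)+\frac{c_s(\delta)}{16}\Bigr)\E_{Z_v}g.
\end{equation}
After subtracting a constant, we may assume that $P(0)=0$.

We now return to the full frame $\fF$ and refine it. Classify the maps $\phi\in\Omega(\fF)$ by the induced map $V\to G/H$. For each class, equip $H+\phi(V)$ with the factor generated by the restrictions of $\cP$ and $P$ and by the homomorphisms to $\T$ which vanish on $H$. Since $8P=0$ and $\deg(2P)\leq2$, this factor has size at most
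\[\sigma(\cP)+(J+3)+3b+3b^2\leq\sigma(\cP)+8b^2\leq R.\]
As in the proof of Lemma \ref{lm:regularisation}, the class splits into the sets $\Omega$ of frames with this factor. Apply Lemma \ref{lm:regularisation} to each of them. Since $\cL(\varepsilon)\leq K^{O(1)}$, we obtain a partition of $\Omega(\fF)$ into sets $\Omega(\fF')$, where every $\fF'$ is $\varepsilon$-regular and satisfies the required bounds on size and dimension. The quantity $g(\phi(v))$ is constant on each part.

Choose $\phi\in\Omega(\fF)$ with probability proportional to $g(\phi(v))$, and let $\fF'$ be the frame whose part contains $\phi$. Given $\fF'$, the map $\phi$ is uniform on $\Omega(\fF')$. So for every colour $j$ and every non-zero $u\in V$, Lemma \ref{lm:equidistribution}(ii) shows that the expected density of $A_j$ in the cell of $\fF'$ indexed by $u$ is within $2^{-2K}$ of $\mathbb{P}(\phi(u)\in A_j)$. By parts (ii) and (iii) of the same lemma, applied to $\fF$, and by \eqref{eq:gain},
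\begin{align*}
\mathbb{P}(\phi(u)\in A_j)&\geq\alpha_j(u)-4\cdot2^{-K}\qquad\text{if }u\neq v,\\
\mathbb{P}(\phi(v)\in A_i)&\geq\alpha_i(v)+c_s(\delta)/16-4\cdot2^{-K}.
\end{align*}
The weight of $\alpha_i(v)$ in $\Phi$ is at least $\lambda^k2^{-k}\geq\lambda^{k+1}$. Consequently,
\[\E\Phi(\fF')\geq\Phi(\fF)+2\kappa-5\cdot2^{-K}\geq\Phi(\fF)+\kappa,\]
and one of the frames $\fF'$ has all the required properties.
\end{proof}

\begin{remark}\label{rem:limits}
The proof of Theorem \ref{thm:general} works equally well with any larger admissible function $c_3$. A polynomial inverse theorem for the $U^4$-norm over $\F_2$ would thus give $n_4(r)\leq r^{O(1)}$. The recent preprint \cite{polynomial-u4} obtains polynomial bounds for this norm over $\F_p$; we have not checked whether it covers $p=2$, and we do not use it.

For $k\geq5$ there are two obstacles. The quasipolynomial inverse theorem of \cite{milicevic-uk} is for high characteristic. More seriously, Theorem \ref{thm:rank} fails in degree four, as a product of two quadratic forms of high rank shows, so Lemma \ref{lm:regularisation} would need a substitute.
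\end{remark}

\appendix

\section{Polynomials and uniformity norms}\label{app:background}

We refer to \cite{tao-ziegler} for the basic theory of non-classical polynomials. Every function $P\colon G\to\T$ satisfies Newton's formula
\begin{equation}\label{eq:newton}
P(x+h_S)=\sum_{I\subseteq S}D_h^IP(x).
\end{equation}
If $P$ has degree at most $d$, where $d\geq1$, then $D_{h_1}\cdots D_{h_d}P$ is a constant. As a function of $h_1,\ldots,h_d$, it is a $d$-linear form with values in $\{0,\frac12\}\cong\F_2$. Its \emph{bias}, the average of $e(D_{h_1}\cdots D_{h_d}P)$, equals $\lVert e(P)\rVert_{U^d}^{2^d}$. It follows that $2P$ has degree at most $d-1$, and hence that $2^dP=0$ if $P(0)=0$.

The norms $\lVert F\rVert_{U^t}$ increase with $t$, and $\lVert F\rVert_{U^1}=|\E F|$. If $Q$ has degree at most $j$, multiplication by $e(Q)$ preserves the $U^{j+1}$-norm, so
\begin{equation}\label{eq:direct}
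|\E F\,e(Q)|\leq\lVert F\rVert_{U^{j+1}}.
\end{equation}
If $b_1,\ldots,b_t$ are $1$-bounded functions on $G^t$ and $b_i$ does not depend on $h_i$, then $t$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Bigl|\E_{h\in G^t}F(h_1+\cdots+h_t)\prod_{i=1}^tb_i(h)\Bigr|\leq\lVert F\rVert_{U^t}.
\end{equation}
This has the following standard consequence, known as the generalised von Neumann theorem (cf.\ \cite{green-tao-linear}).

\begin{lemma}\label{lm:von_neumann}
Let $M\subseteq\F_2^k\setminus\{0\}$ have complexity at most $s$, and let $(F_u)_{u\in M}$ be $1$-bounded functions on a vector space $W$. If $T\colon\F_2^k\to W$ is a uniformly random linear map, then $|\E_T\prod_{u\in M}F_u(Tu)|\leq\lVert F_v\rVert_{U^{s+1}}$ for every $v\in M$.
\end{lemma}

\begin{proof}
There are linear forms $\xi_1,\ldots,\xi_{s+1}$, all equal to $1$ at $v$, such that each other element of $M$ is annihilated by one of them. Replace $Tu$ by $Tu+\sum_i\xi_i(u)h_i$, where the $h_i\in W$ are independent and uniform. This does not change the distribution of $T$. Now apply \eqref{eq:box} for each fixed $T$.
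\end{proof}

We end with the two deep results on which the paper depends.

\begin{theorem}\label{thm:inverse}
There is an absolute constant $C_0\geq2$ such that the following holds with
\[c_1(\delta)=c_2(\delta)=2^{-C_0\cL(\delta)},\qquad c_3(\delta)=2^{-C_0\cL(\delta)^{C_0}}.\]
Let $j\in\{1,2,3\}$ and $\delta\in(0,1]$. If $F\colon G\to\mathbb{C}$ is $1$-bounded and $\lVert F\rVert_{U^{j+1}}\geq\delta$, then there is a polynomial $P\colon G\to\T$ of degree at most $j$ such that $|\E F\,e(-P)|\geq c_j(\delta)\geq c_3(\delta)$.
\end{theorem}

For $j=1$ this follows from Parseval's identity. For $j=2$ it is due to Gowers, Green, Manners and Tao \cite{ggmt}. For $j=3$ it is due to Mili\'cevi\'c \cite{milicevic-u4,milicevic-general}; the passage to non-classical cubics in low characteristic goes back to Tidor \cite{tidor}.

\begin{theorem}\label{thm:rank}
Let $d\in\{1,2,3\}$ and $\delta\in(0,1]$. Let $P\colon G\to\T$ be a polynomial of degree at most $d$ with $\lVert e(P)\rVert_{U^d}\geq\delta$. Then there is a subspace $H\leq G$ of codimension $O(\cL(\delta)^{O(1)})$ such that $P$ has degree at most $d-1$ on every coset of $H$. If $d=2$, one can arrange that $P$ is constant on every coset of $H$.
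\end{theorem}

\begin{proof}
If $d=1$, then $P$ is constant. If $d=2$, the bilinear form $D_{h_1}D_{h_2}P$ has bias at least $\delta^4$, so its radical has codimension at most $4\log(1/\delta)$. For $h$ in the radical, $D_hP$ is a constant which depends additively on $h$. We take $H$ to be the kernel of this homomorphism.

If $d=3$, the trilinear form $D_{h_1}D_{h_2}D_{h_3}P$ has bias at least $\delta^8$. By the theorem of Janzer \cite{janzer} and Mili\'cevi\'c \cite{milicevic-rank} on partition rank, it is a sum of $O(\cL(\delta)^{O(1)})$ terms, each the product of a linear form in one variable and a bilinear form in the other two. We take $H$ to be the common kernel of the linear forms.
\end{proof}

\end{document}
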